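# Circle packings of random Delaunay triangulations: the optimal rate and the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stephenson conjectured, and Ivrii and Marković proved, that the circle packing of the Delaunay triangulation of $N$ random points in a domain approximates the Riemann map. We find the size and the fluctuations of the error. In the whole plane, the displacement from the Poisson points to the centres of their circles has logarithmic variance and converges to a nondegenerate complex Gaussian free field. In a smooth domain the error is $N^{-1/2}$ up to logarithms, and its rescaled $\bar\partial$-derivative converges to white noise.

## 1. Introduction

A *circle packing* of a planar triangulation $T$ is a family of closed disks $D_v$ with disjoint interiors, such that $D_u$ is tangent to $D_v$ whenever $uv$ is an edge. If $T$ has straight edges, the *packing map* $\varphi$ sends each vertex to the centre of its disk and is affine on each triangle. We require $\varphi$ to be an orientation-preserving homeomorphism onto its image, the *carrier*.

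### Previous results

Rodin and Sullivan [RS], and in general He and Schramm [HS2], showed that the map between two fine packings of the same triangulation is nearly conformal. Stephenson's conjecture is different: it says that the combinatorics of a random Delaunay triangulation alone recovers the conformal structure.

Ivrii and Marković [IM] proved the conjecture in the sense of convergence in probability. The most general result in this direction is due to Holden and Yu [HY1], who treat ergodic scale-free environments and apply their theorem to Liouville quantum gravity in [HY2]. For the Poisson–Delaunay triangulation of the plane it gives $\varphi(x)=x+o(|x|)$ almost surely. These results are qualitative. To my knowledge, no rate of convergence and no fluctuation theorem was known.

For linear uniformly elliptic equations, optimal rates and Gaussian limits are known [GO, MN, AKM, DGO]; see also [ARST] for random Beltrami equations. That theory does not cover circle packing. The packing equations are nonlinear, and their linearization has degenerate coefficients that depend on the whole configuration.

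### New results

Call a family of random variables *tame* if $\mathbb P(|Z|>t)\le C\exp(-t^c)$ for all its members, with common constants $C,c>0$.

Let $\Gamma_1,\Gamma_2$ be independent whole-plane Gaussian free fields. These are centred Gaussian fields with covariance kernel $\log(1/|x-y|)$, acting on test functions of integral zero. Convergence of fields means joint convergence in law against any finite set of test functions.

**Theorem A.** *Let $\Pi$ be a Poisson process of intensity $1$ on $\mathbb C$. Almost surely its Delaunay triangulation has a circle packing with carrier $\mathbb C$, unique up to translation, such that $\varphi(x)/x\to1$ as $x\to\infty$. Put $h(x)=\varphi(x)-x$. There is a constant $0<\sigma<\infty$ such that:*

1. *The variables $|h(x)-h(0)|/\sqrt{\log(2+|x|)}$, $x\in\mathbb C$, are tame. So is the largest radius of a disk whose vertex lies in a given unit square.*
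2. *$\mathbb E|h(x)-h(0)|^2=4\sigma^2\log|x|+O(1)$ for $|x|\ge1$.*
3. *As $L\to\infty$, the field $h(L\,\cdot)$ converges in law, modulo constants, to $\sigma(\Gamma_1+i\Gamma_2)$.*

Now let $\Omega$ be a bounded Jordan domain with $C^2$ boundary. Fix distinct $z_1,z_2\in\Omega$, and let $g:\Omega\to\mathbb D$ be conformal with $g(z_1)=0$ and $g(z_2)>0$. Sample either $N$ independent uniform points in $\Omega$, or a Poisson process of intensity $\lambda=N/|\Omega|$.

Keep the Delaunay triangles whose circumdisks lie in $\Omega$. Let $T_N$ be the edge-connected component containing $z_1$, with any holes filled in. This is a triangulated disk. Let $\varphi_N$ be the map of its maximal packing in $\mathbb D$, normalized by $\varphi_N(v_1)=0$ and $\varphi_N(v_2)>0$, where $v_i$ is the vertex nearest to $z_i$.

**Theorem B.**

1. *For every $p$ there is $C$ such that, with probability at least $1-CN^{-p}$,*
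$$|\varphi_N(y)-g(y)|\le \frac{(\log N)^C}{\sqrt N}\quad\text{for all }y\in\Omega\text{ with }\operatorname{dist}(y,\partial\Omega)\ge \frac{(\log N)^C}{\sqrt N}.$$
2. *In the Poisson model, $\sqrt\lambda\,\bar\partial\varphi_N$ converges in law on $\Omega$ to $\sqrt\pi\,\sigma\,g'\,\Xi$. Here $\Xi$ is complex white noise: $\Xi(\chi)$ is a rotation-invariant complex Gaussian with $\mathbb E|\Xi(\chi)|^2=\int|\chi|^2$.*

Since $\sigma>0$, the exponent $1/2$ cannot be improved.

Our boundary rule differs from that of [IM], which keeps every triangle contained in $\Omega$. That rule retains boundary slivers much longer than $N^{-1/2}$, and I claim no rate for it. Part 2 identifies the fluctuations in $\Omega$ modulo holomorphic functions only.

Benjamini and Timár [BT] asked whether parabolic unimodular triangulations have stationary circle packings. Khezeli [K] showed that in general they do not. The Poisson–Delaunay triangulation does.

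**Corollary C.** *There is a translation-invariant random circle packing whose tangency graph, seen from a typical disk, has the law of the Poisson–Delaunay graph seen from a typical vertex.*

### Method

The main step is deterministic. A local change of the points near $x$ changes the packing, up to a similarity, by
$$z\mapsto z+\frac{q}{z-\varphi(x)}+\text{a faster decaying error},$$
with no assumption on degrees (Proposition 5). The size of $q$ is controlled by an area in the packing, so these effects can be summed before anything is known about moments of the radii. This gives a polynomial rate. It then gives an exact representation of $h$ as the Cauchy transform of a stationary martingale difference field, plus a stationary remainder.

Several ideas are borrowed. The maximum principle in Section 3 follows He and Schramm [HS2]. Compactness for maps that are quasiconformal only at large scales comes from [IM]. The use of concentration inequalities in homogenization goes back to Naddaf and Spencer and to [GO]. The lexicographic martingale is used as in [BSW].

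## 2. Conventions and quoted results

$B(x,s)$ is a closed disk, and $\square_j$ is the unit square centred at $j\in\mathbb Z^2$. Constants $C,c$ may change from line to line.

Tameness is equivalent to $\|Z\|_p\le(Cp)^C$ for all $p\ge2$. It is therefore preserved by sums, products, positive powers and conditional expectations.

We write $\Pi^j$ for $\Pi$ with its restriction to $\square_j$ independently resampled, and $F^j=F(\Pi^j)$.

We use basic quasiconformal theory [AIM] and the following results.

**(F1)** A finite triangulated disk has a *maximal packing* in $\mathbb D$, whose boundary disks are tangent to $\partial\mathbb D$. It is unique up to automorphisms of $\mathbb D$ (Koebe–Andreev–Thurston). A locally finite triangulation of the plane has a packing with carrier $\mathbb D$ or $\mathbb C$. In the second case it is unique up to similarities [HS1].

**(F2)** *Discrete Schwarz–Pick lemma* [BS]. Among packings in $\mathbb D$ of a finite triangulated disk, the maximal packing maximizes the hyperbolic distance between the hyperbolic centres of any two interior disks.

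**(F3)** *Circle index lemma* [HS1, Lemma 2.2]. If $\gamma_0,\gamma_1$ are positively oriented homeomorphic parametrizations of two circles and $\gamma_1-\gamma_0$ never vanishes, then its winding number about $0$ is nonnegative.

**(F4)** *Moment Efron–Stein inequality* [BBLM, Theorem 2]. For bounded $F(\Pi)$ and $p\ge2$,
$$\|F-\mathbb EF\|_p\le C\sqrt p\,\Big\|\Big(\sum_j|F-F^j|^2\Big)^{1/2}\Big\|_p.$$
The passage from finitely to countably many variables follows from Jensen's inequality and martingale convergence.

**(F5)** Martingale differences satisfy Burkholder's inequality $\|\sum d_j\|_p\le Cp(\sum\|d_j\|_p^2)^{1/2}$. A real martingale difference array with $\mathbb E\max_jd_j^2\to0$ and $\sum d_j^2\to v$ in probability satisfies $\sum d_j\to N(0,v)$ in law [M].

## 3. Cauchy estimates for circle packings

Let $\mathcal P,\mathcal P'$ be packings, with maps $\varphi,\varphi'$, of two triangulations that have some triangles in common. The *interstice* of a triangle is the closed curvilinear triangle between its three disks. Let $I$ be the union of the interstices of $\mathcal P$ that belong to common triangles.

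The *comparison map* $f:I\to\mathbb C$ is defined on each interstice as the Möbius map onto the corresponding interstice of $\mathcal P'$ that matches the three tangency points. It is continuous and injective. If all triangles at an interior vertex $v$ are common, then $f$ maps $\partial D_v$ onto $\partial D'_v$ preserving orientation, and we extend $f$ harmonically to $D_v$.

The centres of two circles are no farther apart than their Hausdorff distance. Hence, for a complex-affine map $\ell$ and a triangle $\tau$,
$$|f-\ell|\le\eta\text{ on the three circles of }\tau\quad\Longrightarrow\quad|\varphi'-\ell\circ\varphi|\le\eta\text{ on }\tau.\tag{3.1}$$

Fix a smooth radial probability density $\chi_0$ supported in $\mathbb D$. Given a smooth positive function $\varepsilon(\cdot)$ with $|\nabla\varepsilon|\le1$, define the smoothing
$$W(z)=\int f(z+\varepsilon(z)u)\,\chi_0(u)\,dA(u).$$

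**Lemma 1.** *Suppose $B(z_0,2R)$ lies in the carrier of $\mathcal P$. Suppose every triangle whose image meets this ball is common, with image of diameter at most $\varepsilon\le R/100$. Assume $|f(z)-az-b|\le\eta$ on $I\cap B(z_0,2R)$. Put*
$$I_0=I\cap B(z_0,R/2),\qquad I_1=I\cap\{0.9R\le|z-z_0|\le1.1R\}.$$

*(a) For $p,z\in I_0$, we have $|f(z)-f(p)-a(z-p)|\le5\eta|z-p|/R$.*

*Assume also that*
$$|f(z)-f(p)|\ge K^{-1}\operatorname{diam}f(I\cap B(z_0,2R))\qquad(p\in I_0,\ z\in I_1).\tag{3.2}$$

*(b) For $p,z\in I_0$, with $p$ interior to an interstice,*
$$|f(z)-f(p)-f'(p)(z-p)|\le CK\eta|z-p|^2/R^2.$$

*(c) If $\varepsilon(z_0)=\varepsilon$, then $|W(z_0)-f(z_0)|+\varepsilon|\bar\partial W(z_0)|\le CK\eta\varepsilon^2/R^2$.*

*Proof.* We first prove a maximum principle. Let $G$ be continuous on $I\cap B(z_0,2R)$ and rational on each interstice. Suppose that along each circle $\partial D_v\subset B(z_0,R)$, the function $G$ has nonnegative winding number about every point it omits. We claim that $|G|\le m:=\max_{I_1}|G|$ on $I_0$.

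Extend $G$ harmonically into the disks. Then $|G|\le m$ on every disk or interstice that meets $\partial B(z_0,R)$. Take $|t|>m$ outside the images of the circles, which form a nowhere dense set. The winding number of $G-t$ along $\partial B(z_0,R)$ is zero. It also equals the sum of the winding numbers along the enclosed circles plus the number of zeros in the enclosed interstices. So there are no such zeros.

By the open mapping theorem, $G$ is therefore constant on any enclosed interstice where $|G|$ exceeds $m$. That constant value propagates through tangency points until it reaches $I_1$, a contradiction. This proves the claim.

Fix $p\in I_0$ interior to an interstice, and put
$$Q(z)=\frac{f(z)-f(p)}{z-p},\qquad G(z)=\frac{f'(p)}{f(z)-f(p)}-\frac1{z-p}=\frac{f'(p)-Q(z)}{(z-p)Q(z)}.$$
Both singularities at $p$ are removable. Also $p\notin D_v$ and $f(p)\notin D_v'$ for every $v$.

On $\partial D_v$, the function $Q-t$ has the same winding number as $f(z)-f(p)-t(z-p)$. This is zero for $t=0$, and nonnegative by (F3) otherwise. The function $G-t$ is itself a difference of two positively parametrized circles. So the maximum principle applies to $Q$, $Q-a$ and $G$.

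On $I_1$ we have $|Q-a|\le5\eta/R$. This proves (a), for general $p$ by continuity.

Let $d$ be the diameter in (3.2). On $I_1$ we have $d/(CKR)\le|Q|\le Cd/R$, and hence $|G|\le CK\eta/(Rd)$. The upper bounds extend to $I_0$. Since $f'(p)-Q=(z-p)QG$, part (b) follows.

For (c), take $p$ within $\varepsilon$ of $z_0$. By (b) and the maximum principle for harmonic functions, $f$ is within $CK\eta\varepsilon^2/R^2$ of a complex-affine map on $B(z_0,2\varepsilon)$. The smoothing reproduces affine maps exactly, and differentiating its kernel costs a factor $C/\varepsilon$. ∎

## 4. A priori distortion estimates

A *configuration* $\omega$ is a locally finite set in general position whose Delaunay triangles form a locally finite triangulation $T(\omega)$ of $\mathbb C$. A disk is *empty* if its interior misses $\omega$.

Call $B(y,s)$ *good* if:

- every empty disk meeting $B(y,2s)$ has radius at most $s/1000$;
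- the squared circumradii of the triangles meeting $B(y,2s)$ sum to at most $C_0s^2$.

The constant $C_0$ is fixed in Lemma 4. Goodness is scale invariant and depends only on $\omega\cap B(y,3s)$. For a packing map $\varphi$, write
$$S(y,s)=\operatorname{diam}\varphi(B(y,s)).$$

**Lemma 2.** *Let $B(y,s)$ be good. Let $\varphi$ be a packing map of $T(\omega)$, or of a triangulated disk in $T(\omega)$ containing $B(y,2s)$. Then*
$$S(y,s)\le K\operatorname{dist}\big(\varphi(B(y,s)),\varphi(\partial B(y,2s))\big),\qquad K=K(C_0).$$

*Proof.* Let $d$ be this distance, attained at $p\in\varphi(B(y,s))$, and put $S=S(y,s)$. Let $\ell(v)$ be the diameter of the union of the triangles at $v$ that meet $B(y,2s)$. Then $\ell(v)\le s/250$ and $\sum\ell(v)^2\le48C_0s^2$.

Take $d<u<S/2$ and $3s/2\le t\le2s$. The Jordan curve $\varphi(\partial B(y,t))$ comes within $d$ of $p$ and has diameter at least $S$. So it meets $\partial B(p,u)$, say in the triangle $\varphi(\tau)$. This triangle does not contain $p$, so $\partial B(p,u)$ meets its boundary. That boundary is covered by the three disks of $\tau$. Letting $t$ vary gives
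$$\sum_{v:\,D_v\cap\partial B(p,u)\ne\emptyset}\ell(v)\ge s/2.$$

At most $36$ of these disks have radius $r_v\ge u/4$, since each contains a disk of radius $u/4$ inside $B(p,3u/2)$. The others therefore contribute at least $s/4$.

Integrate over $u\in[U,2U]\subset(d,S/2)$. With $A_U=\{U/2\le|z-p|\le3U\}$, we obtain
$$\frac{sU}4\le\sum_{D_v\subset A_U}2r_v\ell(v)\le6U\Big(\sum_{D_v\subset A_U}\ell(v)^2\Big)^{1/2}.$$
Each such annulus accounts for at least $s^2/576$ of $\sum\ell(v)^2$. So only boundedly many can be disjoint, and $S/d$ is bounded. ∎

Lemma 2 gives $S(y,2r)\ge(1+2/K)S(y,r)$. Applied to the balls $B(y',r/2)$ with $|y'-y|=r$, it also gives $S(y,3r/2)\le(1+2K)S(y,r)$. Iterating, we find $\alpha\in(0,1)$ such that, for $t\ge s$,
$$C^{-1}(t/s)^\alpha\le\frac{S(y,t)}{S(y,s)}\le C(t/s)^{1/\alpha},\tag{4.1}$$
$$|\varphi(y')-\varphi(y)|\ge K^{-1}S(y,s/2)\ge C^{-1}S(y,s)\quad\text{if }|y'-y|\ge s.\tag{4.2}$$
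The argument uses only the balls
$$B(y',s')\quad\text{with}\quad s/4\le s'\le t,\quad|y'-y|\le2s'.\tag{4.3}$$

For $X\ge1$, call $\omega$ *$X$-regular at $x$* if $B(y,s)$ is good whenever $100s\ge\max(X,|y-x|^{1/2})$. In that case (4.1) and (4.2) hold whenever $s\ge\max(X,|y-x|^{1/2})$. In particular the carrier is unbounded, so by (F1) it is $\mathbb C$.

**Lemma 3.** *(a) Let $\varphi_n$ be packing maps of configurations $\omega_n$. Suppose that for each $M$, all balls $B(y,s)$ with $|y|\le M$ and $1/M\le s\le M$ are good for large $n$. If $\varphi_n(0)$ is bounded and $S_n(0,1)\asymp1$, then a subsequence converges locally uniformly to a quasiconformal homeomorphism of $\mathbb C$.*

*(b) Suppose packing maps $\varphi_n,\varphi_n'$ converge locally uniformly on an open set $U$ to injective maps $\varphi,\varphi'$. Suppose that on compact subsets of $U$ their triangulations eventually agree and have mesh tending to zero. Then $\varphi'\circ\varphi^{-1}$ is holomorphic on $\varphi(U)$.*

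*Proof.* (a) Estimate (4.1) gives a common local Hölder bound down to scales tending to zero, so a subsequence converges. The limit is nonconstant and satisfies (4.1) and (4.2) at all scales. It is therefore injective and satisfies the metric definition of quasiconformality.

(b) The comparison maps converge locally uniformly to $\varphi'\circ\varphi^{-1}$. By injectivity, (3.2) holds on each small fixed ball with $K$ independent of large $n$. Lemma 1(c), with constants $\varepsilon_n\to0$, gives $W_n\to\varphi'\circ\varphi^{-1}$ and $\bar\partial W_n\to0$ locally uniformly. ∎

**Lemma 4.** *Suppose a random configuration has the following properties:*

- *its restrictions to sets at mutual distances greater than $1$ are independent;*
- *the numbers of points in unit squares are tame;*
- *each disk of radius $t$ is empty with probability at most $Ce^{-ct^2}$.*

*If $C_0$ is large, then the least integer $X$ for which it is $X$-regular at $x$ is tame, uniformly in $x$. All constants depend only on those in the hypotheses.*

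*Proof.* Fix $y\in\mathbb Z^2$ and a large dyadic $s$, and put $m=s^{1/4}$. Except with probability $Cs^2e^{-cm^2}$, every empty disk meeting $B(y,8s)$ has radius at most $m$.

Let $A_j$ be the sum of the squared circumradii of triangles with circumcentre in $\square_j$ and circumradius at most $m$. With $H=2+\operatorname{dist}(j,\omega)$, we have $A_j\le H^2\,\#(\omega\cap B(j,H))^3$. So the $A_j$ are tame, uniformly in $m$.

The variable $A_j$ depends only on $\omega\cap B(j,m+1)$. Split the indices $j\in B(y,9s)$ into $O(m^2)$ classes, each containing $O(s^2/m^2)$ independent variables. By (F5), $(ms)^{-1}\sum(A_j-\mathbb EA_j)$ is tame. Thus $\sum A_j\le C_0s^2$ except with probability $C\exp(-s^c)$.

These two events make $B(y',s')$ good for all $|y'-y|\le1$ and $s\le s'\le2s$. A union bound over dyadic $s\ge X/200$ and $|y-x|\le Cs^2$ finishes the proof. ∎

We fix $C_0$ so that the lemma applies to $\Pi$ and to the processes $\Pi_R$ of Section 8.

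## 5. The effect of a local change

**Proposition 5.** *There are constants $C,\theta>0$ with the following property. Let $\omega,\omega'$ be $X$-regular at $x$ and agree outside $B(x,X)$. Let $\varphi$ be a packing map of $\omega$ with $\varphi(x)=0$, and put $\rho=S(x,X)$. Then there are a packing map $\varphi'$ of $\omega'$ and a number $q$ with $|q|\le C\rho^2$ such that $w=\varphi'-\varphi$ satisfies*
$$|w(y)|\le\frac{C\rho^2}{\rho+|\varphi(y)|},\tag{5.1}$$
$$\Big|w(y)-\frac q{\varphi(y)}\Big|\le\frac{C\rho^{2+\theta}}{|\varphi(y)|^{1+\theta}}\qquad(y\neq x).\tag{5.2}$$
*Moreover, if $y,y'$ lie in triangles $\tau,\tau'$ of $T(\omega)$ and $|\varphi(y)|,|\varphi(y')|\ge t\ge C\rho$, then*
$$|w(y)-w(y')|\le C\rho^2t^{-2}\operatorname{diam}\varphi(\tau\cup\tau').\tag{5.3}$$

*Proof.* Take $x=0$, and start with any $\varphi'$ such that $\varphi'(0)=0$. A triangle that is not common has circumdisk meeting $B(0,X)$, so it lies in $B(0,2X)$. The comparison map $f$ is therefore defined on all interstices outside $B(0,C\rho)$.

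*Step 1: the mesh.* Let $z=\varphi(y)$ with $|z|>\rho$, and put $s=|y|>X$. A triangle containing $y$ lies in $B(y,\sqrt{Xs})$. By (4.1) and (4.2), its image has diameter at most
$$C(X/s)^{\alpha/2}S(y,s)\le C(X/s)^{\alpha/2}|z|.$$
Also $|z|\le C\rho(s/X)^{1/\alpha}$. Fix an irrational $\theta\in(0,\alpha^2/2)$. The image triangle then has diameter at most
$$C|z|(\rho/|z|)^\theta.\tag{5.4}$$

*Step 2: approximate linearity.* For every $\eta>0$ there is $M=M(\eta)$ such that, for each $t\ge M\rho$, some $a_t\ne0$ satisfies
$$|\varphi'(y)-a_t\varphi(y)|\le\eta|a_t|t\quad\text{whenever }|\varphi(y)|\le8t.\tag{5.5}$$

Otherwise, take counterexamples with $t_n/\rho_n\to\infty$, and choose $s_n$ with $S_n(0,s_n)=t_n$. By (4.1), $s_n/X_n\to\infty$. By Lemma 3(a), the maps $\varphi_n(s_n\cdot)/t_n$ and $\varphi_n'(s_n\cdot)/S_n'(0,s_n)$ converge along a subsequence to homeomorphisms $\varphi_\infty,\varphi'_\infty$ of $\mathbb C$ fixing $0$. By Lemma 3(b), $\varphi'_\infty\circ\varphi_\infty^{-1}$ is holomorphic off $0$, and hence linear. Since $\{|\varphi_n|\le8t_n\}\subset B(0,Cs_n)$, this is a contradiction.

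Fix a small absolute $\eta$, and then a large $M$. Rescale the two packings so that $M\rho=1$ and $a_1=1$. By (5.4), for $|z|\ge1$ the image triangles meeting $B(z,|z|/2)$ have diameter at most
$$\varepsilon(z):=|z|^{1-\theta}/400.$$

The map $f$ sends the interstice in $\varphi(\tau)$ into $\varphi'(\tau)$. So (5.4) and (5.5) give $|f(z)-a_tz|\le2\eta|a_t|t$ for $t/4\le|z|\le4t$ and $t\ge1$. They also give $|a_{2t}/a_t-1|\le C\eta$. Since $\eta$ is small,
$$C^{-1}|z|^{1/2}\le|f(z)|\le C|z|^{3/2}\qquad(|z|\ge1/2).\tag{5.6}$$

Condition (3.2) holds at every centre $|z|\ge1$, with $R=|z|/4$ and an absolute $K$. Thus, for all $a,b$, Lemma 1(c) gives
$$|W(z)-f(z)|+|z||\bar\partial W(z)|\le C|z|^{-\theta}\sup_{u\in B(z,|z|/2)}|f(u)-au-b|.\tag{5.7}$$

*Step 3: improving the exponent.* Suppose $f(z)=az+b+O(|z|^\gamma)$ for $|z|\ge1/2$, where $-1\le\gamma\le3/2$ and $\gamma-\theta\notin\mathbb Z$. Then $\bar\partial W=O(|z|^{\gamma-\theta-1})$ by (5.7). Put $m=\lceil\gamma-\theta\rceil$ and
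$$U(z)=\frac1\pi\int_{|u|>1}\Big(\frac zu\Big)^m\frac{\bar\partial W(u)}{z-u}\,dA(u).$$
Splitting the integral at $|u|=|z|/2$ and $|u|=2|z|$ shows that $U=O(|z|^{\gamma-\theta})$ for $|z|\ge1$.

The function $W-U$ is holomorphic on $|z|>1$ and is $O(|z|^{3/2})$. Its Laurent expansion gives
$$f(z)=a'z+b'+q'/z+O(|z|^{\gamma-\theta})$$
with bounded coefficients. So we may replace $\gamma$ by $\max(\gamma-\theta,-1)$.

Start from $\gamma=3/2$. After boundedly many steps we reach $\gamma=-1$, and one more step gives
$$f(z)=az+b+q'/z+O(|z|^{-1-\theta}).$$
The lower bound in (5.6), at a large fixed radius, shows that $|a|\ge1/C$. Replace $\varphi'$ by $(\varphi'-b)/a$. Then
$$f(z)=z+q/z+O(|z|^{-1-\theta}),\qquad|q|\le C.$$

*Step 4: conclusion.* For $|\varphi(y)|\ge2$, estimates (5.1) and (5.2) follow from (3.1) with $\ell(z)=z+q/\varphi(y)$. For $|\varphi(y)|\le2$, they follow because $w$ is bounded there, by (5.5).

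Finally, for $t\ge2$, the function $f(z)-z$ is $Ct^{-2}$-Lipschitz on $I\cap\{|z|\ge t/2\}$. For pairs with $|z-p|\le|p|/8$ this is Lemma 1(a). For other pairs it follows from $f(z)-z=O(1/|z|)$. Applying (3.1) to $\tau$ and $\tau'$ with the same translation $\ell$ gives (5.3). ∎

## 6. A polynomial rate

**Proposition 6.** *There is $\beta\in(0,\theta)$ such that the packing of $\Pi$ can almost surely be normalized to satisfy*
$$|\varphi(y)-\varphi(x)-(y-x)|\le Y_x(1+|y-x|)^{1-\beta}\qquad(x,y\in\mathbb C),\tag{6.1}$$
*where the family $(Y_x)$ is tame.*

*Proof.* Let $X_j$ be the least integer such that both $\Pi$ and $\Pi^j$ are $X_j$-regular at $j$. Put $\kappa=\alpha/8$. By Lemma 4 and a union bound, there is a tame $X^*\ge1$ with
$$X_j\le(X^*+|j|)^\kappa\quad\text{for all }j.$$
Fix any packing map $\varphi$ of $\Pi$. Put $\rho_j=S(j,X_j)$ and $S_t=S(0,t)$. Let $w_j$ be the change given by Proposition 5 for the pair $(\Pi,\Pi^j)$.

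*Step 1: area bounds.* Let $t\ge X^*$ be large, and consider the indices $|j|\le20t$. By (4.1), $\rho_j\le Ct^{-\alpha/2}S_t$.

By (4.2), $\varphi(B(j,X_j))$ contains the disk $E_j=B(\varphi(j),\rho_j/C)$. These disks overlap at most $Ct^{2\kappa}$ times, and lie in a set of diameter $CS_t$. Therefore $\sum\rho_j^2\le Ct^{2\kappa}S_t^2$, and
$$\sum_{|j|\le20t}\rho_j^4\le Ct^{-\alpha/4}S_t^4.\tag{6.2}$$
For the same reason, for every $z_0$,
$$\sum_{|j|\le20t}\frac{\rho_j^4}{(\rho_j+|\varphi(j)-z_0|)^2}\le C\sum_{|j|\le20t}\rho_j\int_{E_j}\frac{dA(z)}{|z-z_0|}\le Ct^{-\alpha/4}S_t^2.\tag{6.3}$$

*Step 2: concentration of shapes.* Let $\zeta=e^{i\pi/3}$. For large $R$, consider the similarity-invariant quantity
$$Z_R=\frac{\varphi(\zeta R)-\varphi(0)}{\varphi(R)-\varphi(0)}.$$
Let $\mathcal G$ be the event that the balls (4.3), with $y=0$, $s=R$ and $t=2R$, are good. It depends only on $\Pi\cap B(0,10R)$, and it implies $|\varphi(R)-\varphi(0)|\ge S_{2R}/C$. Thus $F=Z_R\mathbf 1_{\mathcal G}$ is bounded by a constant. Put $R'=\max(R,X^*)$.

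First consider $|j|>20R'$. Resampling $\square_j$ does not affect $\mathcal G$. Suppose $t<|j|\le2t$ with $t\ge20R'$. Regularity at $j$ gives $|\varphi(y)-\varphi(j)|\ge S_t/C$ for $y\in B(0,R)$. So (5.3) gives
$$|F-F^j|\le C\rho_j^2/S_t^2.$$
Summing (6.2) over dyadic scales, these indices contribute at most $CR^{-\alpha/4}$ to $\sum|F-F^j|^2$.

Now consider $|j|\le20R'$. If $X^*\le R$, then $\mathcal G$ holds for both $\Pi$ and $\Pi^j$, and $|w_j|\le CR^{-\alpha/2}S_R$. Hence
$$|F-F^j|\le CS_R^{-1}\max_{y\in\{0,R,\zeta R\}}|w_j(y)|.$$
By (5.1) and (6.3), the contribution is again at most $CR^{-\alpha/4}$. If $X^*>R$, it is at most $C(X^*)^2$, because $F$ is bounded.

In all cases $\sum_j|F-F^j|^2\le CR^{-\alpha/4}(X^*)^3$. By (F4) and Lemma 4, the bounded deterministic numbers $m_R=\mathbb EF$ satisfy
$$\mathbb P\big(|Z_R-m_R|>R^{-\alpha/10}\big)\le C\exp(-R^c).\tag{6.4}$$

*Step 3: identification of the shape.* By Euclidean invariance, (6.4) holds for every positively oriented equilateral triple of side $R$. A cyclic permutation of the triple replaces $Z$ by $1/(1-Z)$. Hence $m_R(1-m_R)=1+O(R^{-\alpha/10})$, and so
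$$m_R=\zeta^{\pm1}+O(R^{-\alpha/10}).$$

Put $n=\lfloor R^{\alpha/40}\rfloor$ and $r=R/n$. Except with probability $C\exp(-R^c)$, the process $\Pi$ is $r$-regular at $0$, and every elementary triangle of the lattice $r(\mathbb Z+\zeta\mathbb Z)$ in $B(0,2R)$ has shape ratio $m_r+O(n^{-2})$.

Suppose the sign for $m_r$ is $+$. The difference quotients of $\varphi$ along two edges of one triangle then have ratio $1+O(n^{-2})$. Chaining through $O(n)$ triangles, all these quotients equal $a_R(1+O(1/n))$ for some $a_R\ne0$. Thus $\varphi(y)-\varphi(0)=a_Ry+O(|a_R|r)$ at lattice points.

For $|y|\le R$, (4.1) and (4.2) give $S(y,r)\le Cn^{-\alpha}|a_R|R$. So, for a small $\beta>0$,
$$\sup_{|y|\le R}|\varphi(y)-\varphi(0)-a_Ry|\le|a_R|R^{1-\beta}.\tag{6.5}$$
The sign $-$ would give the same estimate with $\bar y$ in place of $y$. This is impossible because $\varphi$ preserves orientation.

Therefore (6.5) holds for all dyadic $R$ above a tame threshold. There $|a_{2R}/a_R-1|\le CR^{-\beta}$, so $a_R=a(1+O(R^{-\beta}))$ for some $a\ne0$. Dividing $\varphi$ by $a$ gives (6.1) for $x=0$. The normalization $\varphi(y)/y\to1$ does not depend on the base point, so stationarity gives the result for every $x$. ∎

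We use this normalization from now on. The radii and the increments of $\varphi$ are then functions of $\Pi$ that commute with translations and rotations. A disk whose vertex lies in $\square_j$ has radius at most $S(j,2X_j)\le CX_j(1+Y_j)$. So these radii, and the $\rho_j$, are tame.

*Proof of Corollary C.* Normalize the packing $\mathcal P$ by $\varphi(0)=0$, and let $J$ be the Jacobian of $\varphi$ at $0$. For measurable $\Phi\ge0$, stationarity and a change of variables give
$$\mathbb E[J\,\Phi(\mathcal P)]=\frac1{\pi R^2}\,\mathbb E\int_{\varphi(B(0,R))}\Phi(\mathcal P-z)\,dA(z).$$
By (6.1), the boundary of $\varphi(B(0,R))$ is within $Y_0(1+R)^{1-\beta}$ of $\partial B(0,R)$. Letting $R\to\infty$ with $\Phi$ bounded shows that $J\,d\mathbb P$ is a probability measure under which $\mathcal P$ is translation invariant.

Next let $\Phi$ be the sum of a bounded nonnegative function of the rooted graph over the centres in a unit square. The integral then differs from the corresponding sum over $\Pi\cap B(0,R)$ by $o(R^2)$ in $L^1$. This identifies the law seen from a typical disk. ∎

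## 7. The Gaussian free field

Put $k(z)=\bar z/(1+|z|^2)$. Since $w_j\to0$ at infinity, $\varphi+w_j$ is a normalized packing map of $\Pi^j$. Let $q_j$ be the coefficient from Proposition 5. Then
$$w_j(y)=q_jk(y-j)+e_j(y),\qquad|e_j(y)|\le V_j(1+|y-j|)^{-1-\beta},\tag{7.1}$$
with $q_j$ and $V_j$ tame. For $|y-j|\ge1+(4Y_j)^{1/\beta}$ this follows from (5.2) and (6.1). For the remaining $y$ it follows from (5.1).

Order $\mathbb Z^2$ lexicographically, and let $\mathcal F_j$ be generated by the restrictions of $\Pi$ to the squares $\square_i$ with $i\le j$. Every square-integrable $F(\Pi)$ has the orthogonal martingale decomposition
$$F-\mathbb EF=\sum_j\mathbb E[F-F^j\mid\mathcal F_j].$$
This is clear for functions of finitely many squares, and follows in general by density. Define
$$\xi_j=-\mathbb E[q_j\mid\mathcal F_j],\qquad u_j(y)=-\mathbb E[e_j(y)\mid\mathcal F_j].$$

Exchanging $\Pi$ and $\Pi^j$ reverses the signs of $q_j$ and $e_j$ and leaves the earlier squares unchanged. So both families are martingale differences. The field $(\xi_j)$ is tame. It is stationary and ergodic, being a factor of an i.i.d. field. By (F5) and (7.1), the sums $u(y)=\sum_ju_j(y)$ converge and are tame.

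The function $x\mapsto\mathbb E[h(x)-h(0)]$ is additive by stationarity and sublinear by (6.1), so it vanishes. We obtain the exact representation
$$h(x)-h(y)=\sum_j\xi_j\big(k(x-j)-k(y-j)\big)+u(x)-u(y).\tag{7.2}$$
Define $\sigma^2=\pi\,\mathbb E|\xi_0|^2$. Its positivity is proved in Section 8.

*Proof of Theorem A(1) and (2).* For $|x|\ge1$,
$$\sum_j|k(x-j)-k(-j)|^2=4\pi\log|x|+O(1).$$
Indeed, the disks of radius $|x|/2$ about $0$ and $x$ each contribute $2\pi\log|x|+O(1)$, and the rest contributes $O(1)$. Part (1) now follows from (7.2) and (F5).

For part (2), expand the square using orthogonality in $j$. The terms involving $u_j$ sum to $O(1)$, because
$$\sup_x\sum_j(1+|x-j|)^{-1}(1+|j|)^{-1-\beta}<\infty.\qquad∎$$

*Proof of Theorem A(3).* Let $\psi\in C_c^\infty(\mathbb C)$ be complex-valued with integral zero. Put
$$H_L(\psi)=\int h(Lx)\psi(x)\,dA(x),\qquad\widehat\psi(z)=\int\frac{\psi(x)}{x-z}\,dA(x).$$
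By (7.2),
$$H_L(\psi)=\sum_jb_{L,j}\xi_j+\int u(Lx)\psi(x)\,dA(x),\qquad b_{L,j}=\int k(Lx-j)\psi(x)\,dA(x).$$
The term involving $u$ has second moment at most $C\sum_j(L+|j|)^{-2-2\beta}\le CL^{-2\beta}$.

We have $Lb_{L,j}-\widehat\psi(j/L)\to0$ uniformly in $j$. Since $\int\psi=0$, we also have $|Lb_{L,j}|\le C(1+|j|/L)^{-2}$. The martingale differences $d_j=\operatorname{Re}(b_{L,j}\xi_j)$ therefore satisfy $\sum\mathbb Ed_j^4\le CL^{-2}$. Approximating $\widehat\psi$ by step functions and using the $L^1$ ergodic theorem gives
$$\sum_jd_j^2\longrightarrow\frac12\,\mathbb E|\xi_0|^2\int|\widehat\psi|^2+\frac12\operatorname{Re}\Big(\mathbb E[\xi_0^2]\int\widehat\psi^{\,2}\Big).\tag{7.3}$$
The indices $|j|>L^2$ are negligible in $L^2$. By (F5), $\operatorname{Re}H_L(\psi)$ is asymptotically a centred Gaussian with variance (7.3).

Rotation invariance of $\Pi$ shows that $H_L(\psi)$ has the same law as $H_L(\psi_t)$, where $\psi_t(x)=e^{-it}\psi(e^{-it}x)$. Since $\widehat{\psi_t}(z)=e^{-2it}\widehat\psi(e^{-it}z)$, this substitution multiplies $\int\widehat\psi^{\,2}$ by $e^{-4it}$. Take $\psi=\bar\partial\chi$ with $\chi$ real and nonzero, so that $\widehat\psi=-\pi\chi$. It follows that $\mathbb E[\xi_0^2]=0$.

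By Plancherel's theorem, the limiting variance is therefore
$$\frac{\sigma^2}{2\pi}\int|\widehat\psi|^2=\sigma^2\iint\psi(x)\overline{\psi(y)}\log\frac1{|x-y|}\,dA(x)\,dA(y).\tag{7.4}$$
This is the variance of $\operatorname{Re}\,\sigma(\Gamma_1+i\Gamma_2)(\psi)$. The Cramér–Wold theorem gives joint convergence. ∎

## 8. The limit is nondegenerate

For two configurations as in Proposition 5, with normalized packings, write
$$q(\omega,\omega')=\lim_{y\to\infty}y\,w(y).$$
This formula shows that
$$q(\omega,\omega'')=q(\omega,\omega')+q(\omega',\omega'').\tag{8.1}$$
Suppose that $\sigma=0$. We show that $q$ then vanishes for almost every local change, and exhibit a change for which it does not.

*Step 1: $q$ vanishes.* Let $\Lambda$ be the $n\times n$ block of unit squares centred at $0$, with $n$ odd. Let $\Pi^\Lambda$ be obtained by resampling $\Lambda$ with fresh randomness.

The derivation of Theorem A(2) applies with the translates of $\Lambda$ by $n\mathbb Z^2$ in place of unit squares. It gives $\sigma^2=\pi n^{-2}\mathbb E|\xi_0^{(n)}|^2$ for the corresponding martingale difference $\xi_0^{(n)}$. Hence $\xi_0^{(n)}=0$. Conditioning further,
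$$\mathbb E[q(\Pi,\Pi^\Lambda)\mid\Pi\cap\Lambda]=0.$$

The pair $(\Pi^0,\Pi^\Lambda)$ has the same law as $(\Pi,\Pi^\Lambda)$, and $q_0=q(\Pi,\Pi^\Lambda)-q(\Pi^0,\Pi^\Lambda)$ by (8.1). Each of the two pairs is independent of the sample in $\square_0$ that it does not use. Therefore
$$\mathbb E[q_0\mid\Pi\cap\Lambda,\ \Pi^0\cap\Lambda]=0.$$
Letting $n\to\infty$, martingale convergence gives $q_0=0$ almost surely. Resampling squares one at a time and using (8.1), we get $q(\Pi,\Pi^\Lambda)=0$ almost surely for every block $\Lambda$.

*Step 2: inserting a stretched lattice.* Put $\mu=1/100$ and $A(y)=y+\mu\bar y$. The elementary triangles of the lattice $A^{-1}(\mathbb Z+\zeta\mathbb Z)$ are acute, so they form its Delaunay triangulation. This remains true if each point moves by at most $1/100$.

Form $\Pi_R$ by replacing $\Pi\cap B(0,R)$ with the points of this lattice in $B(0,R-1)$, each moved by an independent uniform vector in $B(0,1/100)$. The hypotheses of Lemma 4 hold uniformly in large $R$. For the third one, note that a large disk either contains one of the inserted points or has a fixed fraction of its area outside $B(0,R)$.

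If $\Lambda\supset B(0,R)$, the law of $(\Pi_R,\Pi^\Lambda)$ is absolutely continuous with respect to that of $(\Pi,\Pi^\Lambda)$. Step 1 and (8.1) give $q(\Pi,\Pi_R)=0$ almost surely.

For each large $R$ we can thus choose a realization such that $q(\Pi,\Pi_R)=0$, both configurations are $\sqrt R$-regular at $0$, and $Y_0\le R^{\beta/2}$. With $\varphi(0)=0$, (6.1) shows that $\varphi(R\,\cdot)/R$ tends locally uniformly to the identity.

Apply Proposition 5 with $X=R$, so that $\rho\asymp R$, and let $\varphi_R'$ be the resulting packing map of $\Pi_R$. By (5.1) and (4.1), the maps $\varphi_R'(R\,\cdot)/R$ satisfy the hypotheses of Lemma 3(a). A subsequence converges to a quasiconformal map $\Psi$. Since $q=0$, (5.2) gives
$$\Psi(y)=y+O(|y|^{-1-\theta}).\tag{8.2}$$

Now apply Lemma 3(b) twice. Comparison with the packing of $\Pi$ shows that $\Psi$ is conformal outside $\overline{\mathbb D}$. Comparison with the regular hexagonal packing shows that $\Psi\circ A^{-1}$ is conformal on $A(\mathbb D)$. So $\Psi$ has Beltrami coefficient $\mu\mathbf 1_{\mathbb D}$.

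By uniqueness for the Beltrami equation, $\Psi(y)=y+\mu\bar y$ in $\mathbb D$ and $\Psi(y)=y+\mu/y$ outside. This contradicts (8.2). Hence $\sigma>0$, and Theorem A is proved. ∎

## 9. Proof of Theorem B

Constants may now depend on $\Omega,z_1,z_2$ and $p$. Realize the sample as the restriction to $\Omega$ of a whole-plane Poisson process of intensity $\lambda$. Let $\varphi$ be its normalized packing map, with $\varphi(z_1)=z_1$. Put
$$d(z)=\operatorname{dist}(z,\mathbb C\setminus\Omega),\qquad\varepsilon=N^{-1/2}(\log N)^{C_1}.$$

Apply Theorem A(1), Proposition 6 and Lemma 4 at the points of a grid of spacing $\lambda^{-1/2}$. If $C_1$ is large, then except with probability $O(N^{-p-1})$:

- $|\varphi(y)-y|\le\varepsilon$ on a fixed neighbourhood of $\overline\Omega$;
- every ball $B(y,s)$ with $y\in\Omega$ and $s\ge\varepsilon$ is good.

Conditioning on exactly $N$ points in $\Omega$ multiplies the failure probability by $O(\sqrt N)$. So it suffices to argue deterministically on this event.

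A triangle with circumdisk in $\Omega$ is Delaunay for the sample exactly when it is Delaunay for the whole process. Since $\Omega$ is simply connected, the filled holes agree as well. Thus $T_N$ is part of the whole-plane triangulation, and it covers $\{d>\varepsilon\}$.

Let $\mathcal P$ be the corresponding part of the whole-plane packing. It lies within $4\varepsilon$ of $\Omega$, its triangles have diameter at most $3\varepsilon$, and its carrier contains $\{d\ge3\varepsilon\}$. Let $f$ be the comparison map from $\mathcal P$ to the maximal packing $\mathcal P'$.

*Step 1: a boundary estimate.* Let $d=d(z)\ge C_2\varepsilon$ with $C_2$ large, and put $E=f(I\cap B(z,d/100))$. We claim that
$$\operatorname{diam}E\le Cd,\qquad\operatorname{dist}(E,\partial\mathbb D)\le Cd.\tag{9.1}$$

For any automorphism $M$ of $\mathbb D$, apply Lemma 1(a) to $\mathcal P$ and $M(\mathcal P')$, with $R=d/4$, $a=b=0$ and $\eta=1$. This gives $\operatorname{diam}M(E)\le2/5$. Choosing $M$ with $0\in M(E)$ shows that $E$ has bounded hyperbolic diameter. Also, $E$ contains a whole circle $\partial D_v'$ with $D_v\subset B(z,d/100)$.

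Since $\partial\Omega$ is $C^2$, there is a disk of fixed radius, within $d+10\varepsilon$ of $z$, that avoids the $5\varepsilon$-neighbourhood of $\Omega$. Its complement in the sphere is a round disk containing $\mathcal P$. In the hyperbolic metric of that complement, $D_v$ and $D_{v_1}$ are at distance at least $\log(1/d)-C$.

By (F2), the hyperbolic centre of $D_v'$ is at least that far from $0$. Together with the bounded hyperbolic diameter of $E$, this proves (9.1).

*Step 2: holomorphic approximation.* Apply Lemma 1 at $z$ with $R=d/200$, $a=0$ and $\eta\le Cd$. To check (3.2), note that for each $z'\in I$ we have $f(z')=\varphi_N(y)$ for some $y$ with $|y-z'|\le3\varepsilon$. So (3.2) follows from (4.1) and (4.2) for $\varphi_N$ at scales comparable to $R$.

By part (a), $f$ is $C$-Lipschitz on $I\cap B(z,R/2)$. Both $f(z)$ and $\varphi_N(z)$ lie in the convex hull of $f(I\cap B(z,10\varepsilon))$. Smoothing at the constant scale $3\varepsilon$ and using part (c), we get
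$$|W-\varphi_N|+|f-\varphi_N|\le C\varepsilon,\qquad|\bar\partial W|\le C\varepsilon/d,\qquad1-|\varphi_N|\le Cd\tag{9.2}$$
on $\{d\ge C_2\varepsilon\}$.

By Kellogg's theorem, $g$ is bi-Lipschitz. Put $\Omega'=g^{-1}((1-C_3\varepsilon)\mathbb D)$, with $C_3$ so large that (9.2) holds on $\overline{\Omega'}$. The Cauchy transform $U$ of $\mathbf 1_{\Omega'}\bar\partial W$ satisfies
$$|U(z)|\le C\varepsilon\int_{\Omega'}\frac{dA(u)}{d(u)|z-u|}\le C\delta,\qquad\delta:=\varepsilon\log^2(1/\varepsilon).$$
Indeed, each dyadic layer of $d$ contributes $O(\log(1/\varepsilon))$ to the integral. Thus $W-U$ is holomorphic in $\Omega'$ and within $C\delta$ of $\varphi_N$.

*Step 3: identification of the limit.* Put $F(z)=(W-U)(g^{-1}((1-C_3\varepsilon)z))$ on $\overline{\mathbb D}$. On the unit circle, $|F|=1+O(\delta)$ by (9.2). Its winding number there is $1$, because $\varphi_N$ is an orientation-preserving homeomorphism with $\varphi_N(v_1)=0$. Hence
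$$F(z)=\frac{z-z_0}{1-\bar z_0z}\,e^{G(z)},$$
where $G$ is holomorphic and $|\operatorname{Re}G|\le C\delta$. The Schwarz integral formula gives
$$|G(z)-G(0)|\le C\delta\log\frac2{1-|z|}.$$

The normalization and the Lipschitz bound show that $\varphi_N(z_1)=O(\varepsilon)$ and that $\varphi_N(z_2)$ is within $C\varepsilon$ of the positive axis. The first fact gives $z_0=O(\delta)$, and the second then gives $e^{G(0)}=1+O(\delta)$. Therefore
$$|\varphi_N-g|+|f-g|\le C\varepsilon\log^3(1/\varepsilon)\quad\text{on }\{d\ge C\varepsilon\}.\tag{9.3}$$
This proves part 1.

*Step 4: fluctuations.* Work in a fixed compact subset of $\Omega$, and put $R=\varepsilon^{1/4}$. Let $M_z$ be the Möbius map that agrees with $g$ to second order at $z$. By (9.3), $M_z^{-1}\circ f$ is within $CR^3$ of the identity on $I\cap B(z,2R)$. There it is the comparison map to the image under $M_z^{-1}$ of the corresponding part of $\mathcal P'$, and it satisfies (3.2).

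By Lemma 1(a) and (b), on $I\cap B(z,100\varepsilon)$ it is within $C\varepsilon^{9/4}$ of a complex-affine map $\ell_z$ of slope $1+O(\varepsilon^{1/2})$. Let $P_z$ be the quadratic Taylor polynomial of $M_z\circ\ell_z$ at $z$. On $B(z,100\varepsilon)$ we then have
$$f=P_z+O(\varepsilon^{9/4})\ \text{ on }I,\qquad P_z'=g'+O(\varepsilon^{1/2}),\qquad P_z''=O(1).$$

If $|z-z'|\le4\varepsilon$, the quadratic $P_z-P_{z'}$ is $O(\varepsilon^{9/4})$ at three points of $I$ with mutual distances comparable to $\varepsilon$. By interpolation, the same bound holds on all of $B(z,100\varepsilon)$.

Take a partition of unity $(\chi_z)_{z\in\varepsilon\mathbb Z^2}$, with supports in $B(z,2\varepsilon)$ and gradients $O(1/\varepsilon)$. Since $\sum\bar\partial\chi_z=0$, the function $\widetilde W=\sum\chi_zP_z$ satisfies $\bar\partial\widetilde W=O(\varepsilon^{5/4})$.

By (3.1), $\varphi_N(y)=P_z(\varphi(y))+O(\varepsilon^2)$ for $|y-z|\le2\varepsilon$. Writing $h_\lambda(y)=\varphi(y)-y$, we obtain
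$$\varphi_N=\widetilde W+g'h_\lambda+O(\varepsilon^{3/2}).$$
Hence, for $\chi\in C_c^\infty(\Omega)$,
$$\sqrt\lambda\int\varphi_N\,\bar\partial\chi=\int\sqrt\lambda\,h_\lambda\,\bar\partial(g'\chi)+O(\sqrt\lambda\,\varepsilon^{5/4}).$$

The error tends to zero. In the Poisson model, $\sqrt\lambda\,h_\lambda$ has the law of $h(\sqrt\lambda\,\cdot)$ modulo constants. Apply Theorem A(3) and (7.4) to $\psi=\bar\partial(g'\chi)$, for which $\widehat\psi=-\pi g'\chi$. The real part of the limit is a centred Gaussian with variance $\frac12\pi\sigma^2\int|g'\chi|^2$. Since this holds for every complex $\chi$, part 2 follows. ∎
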